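\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,cite}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\an}{\mathfrak{a}+\mathfrak{n}}
\newcommand{\tr}{\triangleright}
\newcommand{\tl}{\triangleleft}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\tgt}{\mathsf{t}}

\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\begin{document}

\begin{center}
{\Large\bf Exact Star Products on Compact Quantum Groups:\\[0.3em]
Drinfeld Twists as Fourier Integral Operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
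Star products built from the twist of a Drinfeld--Jimbo algebra are usually
formal power series. Let $K$ be a compact, simply connected, simple Lie group.
We show that the quantum group $K_q$ has a unitary twist which is a distribution
on $K\times K$, depends smoothly on $q$, and is a semiclassical Fourier integral
operator. Consequently the product of $K_q$ extends to all smooth functions on
$K$, has a formal star product as its Taylor series, and is itself a Fourier
integral operator. Its canonical relation is the multiplication of the
Lu--Weinstein symplectic groupoid. Thus the quantization scheme of Karasev,
Weinstein, and Zakrzewski holds for $K_q$, globally and with exact associativity.
Exact covariant star products are also obtained for the quantum plane, quantum
Euclidean 4-space, and the symmetric spaces of $K$.
\end{abstract}

\section{Introduction}

A quantum space can be given by generators and relations which depend on a number
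$q$. It can also be given by a star product, a formal series of bidifferential
operators on the classical space. The first description is exact, but it is
confined to polynomials and hides the geometry. The second applies to all smooth
functions, but no number can be inserted for the parameter. Drinfeld twists
\cite{Dr} connect the two. Blohmann \cite{Bl1} showed that suitable twists produce
the quantum plane, quantum Euclidean 4-space, and quantum Minkowski space as
covariant formal star products. He worked with the matrices of the twist in
irreducible representations, and later reconstructed its low orders from them
\cite{Bl2}. For numerical $q$ unitary twists exist as well \cite{KL,NT1}, again as
collections of matrices. To multiply functions with them one has to control these
matrices for all highest weights at once.

There is an old prediction of what the result should be. According to Karasev
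\cite{Ka}, Weinstein \cite{We}, and Zakrzewski \cite{Za}, the quantum product on a
Poisson manifold should be an oscillatory integral whose phase generates the
multiplication of the symplectic groupoid. For Poisson--Lie groups the groupoid
was constructed by Lu and Weinstein \cite{LW}. It has a second multiplication,
which should account for the coproduct. We therefore ask: Is the product of a
Drinfeld--Jimbo quantum group an exact product of smooth functions, and is it the
oscillatory integral predicted by the groupoid? We prove that both answers are
yes for every compact, simply connected, simple group.

The closest earlier results are the following. Formal products on $C^\infty(K)$
with undeformed coproduct were constructed in \cite{BFGP}. Strict deformation
quantization was proved for $SU(n)$ in \cite{Na}, and for the polynomial functions
on any $K$ in \cite{NT2}. Twists given by oscillatory integrals are known in
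triangular cases, for abelian and certain solvable groups \cite{Ri2,BG}. The
groupoid scheme has been developed for germs and for leading amplitudes
\cite{CDW,CL}, and by means of singular polarizations for projective spaces
\cite{BCQT}. Our starting point is due to Toledano Laredo \cite{TL}, who obtained a
formal twist as a connection matrix of the dynamical Knizhnik--Zamolodchikov (KZ)
equation. He and Xu \cite{TLX} showed, using \cite{EEM}, that its formal classical
limit in one tensor factor gives Boalch's Stokes map \cite{Bo1}. Stokes matrices of
this equation at numerical parameters are studied in \cite{Xu2}. What we add is
control which is uniform in the representations of both tensor factors. It comes
from treating the equation as a Schr\"odinger equation and the twist as its
scattering operator.

In Sec.~\ref{sec:twist} we show that the scattering operator is a smooth family of
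distributions (Prop.~\ref{pr:smooth}) and a twist for $K_q$
(Theorem~\ref{th:twist}). In Sec.~\ref{sec:star} we deduce exact star products on
$K$ (Theorem~\ref{th:star}), which form a strict deformation quantization of
$C^\infty(K)$ (Prop.~\ref{pr:strict}), and on several quantum spaces
(Props.~\ref{pr:flat} and \ref{pr:sym}). Sec.~\ref{sec:fio} contains the main
results: the twist is a Fourier integral operator (Theorem~\ref{th:fio}), and the
product and coproduct of $K_q$ quantize the Lu--Weinstein double groupoid
(Theorem~\ref{th:main}).

We fix the following notation. $K$ is compact, simply connected, and simple, with
Lie algebra $\mathfrak k$, maximal torus $T$, and complexifications $G$ and $\g$. We
put $\p=i\mathfrak k$ and $\mathfrak a=i\operatorname{Lie}T$. The invariant bilinear
form is positive on $\p$, gives short roots square length $2$, and identifies weights
with elements of $\mathfrak a$. Root vectors satisfy $e_\alpha^*=e_{-\alpha}$ and
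$(e_\alpha,e_{-\alpha})=1$. The Casimir tensor is
\[
 \Omega=\Omega^0+\Omega',\qquad \Omega^0\in\mathfrak a\otimes\mathfrak a,\qquad
 \Omega'=\sum_\alpha\Omega^\alpha,\qquad \Omega^\alpha=e_\alpha\otimes e_{-\alpha},
\]
where $\alpha$ runs through all roots. Likewise $\eta=\eta^0+\sum_\alpha\eta^\alpha$
for $\eta\in\p$. We choose a regular $m\in\mathfrak a$, call $\alpha$ positive if
$\alpha(m)>0$, and let $AN\subset G$ be the Iwasawa subgroup with Lie algebra $\an$.
Numerical subscripts indicate tensor factors, so $m_1=m\otimes1$ and
$\F_{12,3}=(\Delta\otimes\id)(\F)$. The parameter $h$ is a real number, and
$q=e^{-\pi h}$.

\section{Drinfeld Twists for Real $q$}
\label{sec:twist}

\subsection{Smooth Families of Distributions}

For $H=K^n$ let $\Ocal(H)$ be the span of the matrix coefficients of the irreducible
representations $V_\lambda$. Its dual is the $*$-algebra
$\U(H)=\prod_\lambda\operatorname{End}V_\lambda$, which acts on $\Ocal(H)$ by
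\[
 \langle a\tr f,b\rangle=\langle f,ba\rangle,\qquad
 \langle f\tl a,b\rangle=\langle f,ab\rangle .
\]
The algebra $\U(H)$ contains the group and its enveloping algebra. The distributions
on $H$ are the elements whose operator norms $\|a\|_\lambda$ grow at most
polynomially in $\lambda$.

\begin{Definition}
A family $a_h\in\U(H)$, $h\in\mathbb R$, is called smooth if it is smooth in each
$V_\lambda$ and if for all $k$ and $h_0$ there are $c,N$ with
$\|\partial_h^ka_h\|_\lambda\le c(1+|\lambda|)^N$ for $|h|\le h_0$.
\end{Definition}

Smooth families form a $*$-algebra. Each derivative of such a family is locally
bounded in a Sobolev space of negative order. Hence, for any manifold $X$, pairing
with $a_h$ is a continuous map $C^\infty(H\times X)\to C^\infty(\mathbb R\times X)$.

Let $M(s)$, $s\ge0$, be self-adjoint, continuous, and polynomially bounded in each
$V_\lambda$. We denote by $Z[M]$ the limit for $s\to\infty$ of the unitary solution of
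\begin{equation}
\label{eq:Z}
 \partial_sZ=ie^{-s}M(s)Z,\qquad Z(0)=1 .
\end{equation}

\begin{Lemma}
\label{le:smooth}
Suppose that $M$ depends smoothly on $(h,s)$, and that for all $k,h_0$ there are $c,N$
with $\|\partial_h^kM(s)\|_\lambda\le c(1+s)^N(1+|\lambda|)^N$ for $|h|\le h_0$. Then
$Z(s)$ converges together with all $h$-derivatives, and $Z[M]$ is a smooth family.
\end{Lemma}

\begin{proof}
For $k\ge1$ variation of constants gives
\begin{equation}
\label{eq:duhamel}
 Z(s)^{-1}\partial_h^kZ(s)=i\sum_{j=1}^k\binom kj\int_0^s e^{-r}
 Z(r)^{-1}\,\partial_h^jM(r)\,\partial_h^{k-j}Z(r)\,dr .
\end{equation}
Since $Z$ is unitary, induction on $k$ bounds the integrand by $e^{-r}$ times a
polynomial in $r$ and $|\lambda|$.
\end{proof}

\subsection{The Twist as a Scattering Operator}

Let $U(t,t')\in\U(K^2)$, $t,t'>0$, be the unitary propagator of
\begin{equation}
\label{eq:dkz}
 \partial_t\psi=i\Bigl(m_1+\frac{h\Omega}{t}\Bigr)\psi .
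\end{equation}
For small $t$ the solutions behave like $t^{ih\Omega}$, and for large $t$ like
$D(t):=e^{itm_1}t^{ih\Omega^0}$. We define
\begin{equation}
\label{eq:F}
 \F=\F_h:=\lim_{t\to\infty,\ \epsilon\to0}
 D(t)^{-1}\,U(t,\epsilon)\,\epsilon^{ih\Omega}.
\end{equation}

\begin{Proposition}
\label{pr:smooth}
The limit exists and is a smooth family of unitaries. It is counital and commutes
with $\Delta(T)$. Its Taylor coefficients at $h=0$ lie in $U(\g)\otimes U(\g)$, and
\begin{equation}
\label{eq:first}
 \F=1+h\sum_\alpha\Bigl(\frac\pi2\sgn\alpha(m)
 -i\gamma-i\log|\alpha(m)|\Bigr)\Omega^\alpha+O(h^2),
\end{equation}
where $\gamma$ is Euler's constant.
\end{Proposition}

\begin{proof}
With $t=e^{-s}$, the function $t^{-ih\Omega}U(t,1)$ solves Eq.~\eqref{eq:Z} for
\begin{equation}
\label{eq:M0}
 M^0(s)=-e^{ish\Omega}\,m_1\,e^{-ish\Omega}.
\end{equation}
At infinity we must first remove the term $h\Omega'/t$, which is not integrable. The
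element $Y=-i\sum_\alpha\Omega^\alpha/\alpha(m)$ is self-adjoint and satisfies
$i[Y,m_1]=-\Omega'$. Put $\tau=1/t$. Then $e^{ih\tau Y}U(t,1)$ solves an equation of
the form \eqref{eq:dkz} with generator
\begin{equation}
\label{eq:normal}
 e^{ih\tau Y}(m_1+h\tau\Omega)e^{-ih\tau Y}-h\tau^2Y
 =m_1+h\tau\Omega^0+\tau^2E(\tau),
\end{equation}
where, by Taylor's formula,
\begin{equation}
\label{eq:E}
 E(\tau)=-hY+ih^2\int_0^1e^{ihv\tau Y}\,[Y,\Omega^0+v\Omega']\,e^{-ihv\tau Y}\,dv .
\end{equation}
With $t=e^s$, the function $D(t)^{-1}e^{ihY/t}U(t,1)$ therefore solves
Eq.~\eqref{eq:Z}, with initial value $e^{-im_1}e^{ihY}$ in place of $1$, for
\begin{equation}
\label{eq:Minf}
 M^\infty(s)=D(e^s)^{-1}E(e^{-s})D(e^s).
\end{equation}
In each representation $D(t)^{-1}e^{ihY/t}D(t)$ tends to $1$ with all
$h$-derivatives. So the limit exists, and
\begin{equation}
\label{eq:factor}
 \F=Z[M^\infty]\;e^{-im_1}\,e^{ihY}\;Z[M^0]^{-1}.
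\end{equation}
All exponentials in $M^0$ and $M^\infty$ are unitary. Differentiation in $h$ only
brings down factors $s\Omega$, $s\Omega^0$, and $v\tau Y$. Hence
Lemma~\ref{le:smooth} applies and $\F$ is smooth.

At $h=0$ we have $M^\infty=0$ and $M^0=-m_1$, and each Taylor coefficient of
$M^\infty$ and $M^0$ stays in a fixed filtration degree of $U(\g)^{\otimes2}$.
Conjugation by $e^{itm_1}$ preserves this filtration. By Eqs.~\eqref{eq:duhamel} and
\eqref{eq:factor}, the Taylor coefficients of $\F$ lie in $U(\g)^{\otimes2}$. The
convergence of derivatives allows us to differentiate under the limit in
Eq.~\eqref{eq:F}. The coefficient of $h$ is
\[
 i\sum_\alpha\lim_{\epsilon\to0}\Bigl(\log\epsilon
 +\int_\epsilon^\infty e^{-it\alpha(m)}\frac{dt}t\Bigr)\Omega^\alpha ,
\]
which gives Eq.~\eqref{eq:first}. If one representation is trivial, then
$\Omega=\Omega^0=0$ and $\F=1$. Finally, every factor in Eq.~\eqref{eq:F} commutes
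with $\Delta(T)$.
\end{proof}

Since $m_1+m_2$ commutes with Eq.~\eqref{eq:dkz}, we may use $-m_2$ instead of $m_1$ in
the definition of $\F$. In particular, $\F_{21}$ arises from $\F$ by the substitution
$m\mapsto-m$.

With $z=it$, Eq.~\eqref{eq:dkz} becomes the dynamical KZ equation, and the Taylor
series of $q^{-\Omega^0/2}\F q^{\Omega/2}$ is the inverse of Toledano Laredo's twist
$J_+$ \cite{TL,TLX}. The two extra factors are coboundaries of exponentials of the
quadratic Casimirs of $\mathfrak a$ and $\g$. Thus the Taylor series of $\F$ is a
formal Drinfeld twist of the kind used in \cite{Bl1}.

\subsection{The Coassociator}

The KZ associator is
$\Phi=\lim_{\epsilon\to0}\epsilon^{-ih\Omega_{23}}Q(1-\epsilon,\epsilon)
\epsilon^{ih\Omega_{12}}$, where $Q$ is the propagator of
$\partial_w\psi=ih(\Omega_{12}/w+\Omega_{23}/(w-1))\psi$. The formal version of the next
statement is proved in \cite{TL}. Unitarity allows a direct proof for real $h$.

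\begin{Proposition}
\label{pr:assoc}
For all real $h$ we have $\F_{12}\,\F_{12,3}=\F_{23}\,\F_{1,23}\,\Phi$.
\end{Proposition}

\begin{proof}
Fix three representations. On the quadrant $x,y>0$ consider $d\psi=i\omega\psi$ with
\[
 \omega=m_1\,dx-m_3\,dy+h\bigl(\Omega_{12}\,d\log x+\Omega_{23}\,d\log y
 +\Omega_{13}\,d\log(x+y)\bigr).
\]
This unitary connection is flat, because $[\Omega_{jk},m_j+m_k]=0$ and
$\Sigma=\Omega_{12}+\Omega_{13}+\Omega_{23}$ commutes with each $\Omega_{jk}$. Put
\[
 D(x,y)=e^{i(xm_1-ym_3)}\,x^{ih\Omega^0_{12}}\,y^{ih\Omega^0_{23}}\,
 (x+y)^{ih\Omega^0_{13}} .
\]
Let $\ell=1/\epsilon$, and write $\approx$ for equality up to $o(1)$ as $\epsilon\to0$.
Two unitary propagators differ at most by the $L^1$ distance of their generators.
We compute the transports $P_1,P_2,P_3$ along the segments
\[
 (\epsilon^2,\epsilon)\to(\epsilon^2,\ell^2)\to(\ell,\ell^2)\to(\ell^2,\ell^2).
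\]
On the first segment we may replace $x+y$ by $y$, and on the second we may drop
$\Omega_{13}$. Both errors are $O(\epsilon)$. By Eq.~\eqref{eq:F},
\[
 P_1\approx S\,\F_{12,3}\,\epsilon^{-ih(\Omega_{13}+\Omega_{23})},\qquad
 P_2\approx D(\ell)_{12}\,\F_{12}\,\epsilon^{-2ih\Omega_{12}},
\]
where $S=e^{-i\ell^2m_3}\ell^{2ih(\Omega^0_{13}+\Omega^0_{23})}$. On the third segment we
transform by $\exp ih(Y_{12}/x+Y_{13}/(x+y))\approx1$. As in Eq.~\eqref{eq:normal}, this
replaces $\Omega$ by $\Omega^0$ up to $O(x^{-2})$. Therefore
\[
 P_3\approx D(\ell^2,\ell^2)D(\ell,\ell^2)^{-1},\qquad
 D(\ell,\ell^2)\approx D(\ell)_{12}\,S .
\]
Now $S$ commutes with $\F_{12}$ and $\Omega_{12}$, and $\Omega_{12}$ commutes with
$\F_{12,3}$. So the total transport is
\[
 P\approx D(\ell^2,\ell^2)\,\F_{12}\F_{12,3}\,
 \epsilon^{-ih\Omega_{12}}\epsilon^{-ih\Sigma}.
\]
The same computation for the path reflected in the diagonal, which starts at
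$(\epsilon,\epsilon^2)$, gives
\[
 P'\approx D(\ell^2,\ell^2)\,\F_{23}\F_{1,23}\,
 \epsilon^{-ih\Omega_{23}}\epsilon^{-ih\Sigma}.
\]
On the segment from $(\epsilon^2,\epsilon)$ to $(\epsilon,\epsilon^2)$ the sum $x+y$ is
constant and the terms with $m$ contribute $O(\epsilon)$. In the variable
$w=x/(x+y)$ we find the transport
$P''\approx\epsilon^{ih\Omega_{23}}\Phi\,\epsilon^{-ih\Omega_{12}}$. Flatness gives
$P=P'P''$. The claim follows by canceling unitary factors and letting $\epsilon\to0$.
\end{proof}

\subsection{Identification of the Quantum Group}

Since $\Phi$ is invariant, the coproduct $\Delta_h(a):=\F\Delta(a)\F^{-1}$ is
coassociative. We put $\R_h:=\F_{21}q^{\Omega}\F^{-1}$. To identify these structures we
use two known results. Let $0<q<1$, and let $\U(K_q)$ be the dual of $\Ocal(K_q)$, with
coproduct $\Delta_q$ and universal $R$-matrix $\R$.
\begin{itemize}
\item[(a)] There are an identification $\U(K_q)=\U(K)$ of $*$-algebras, respecting
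highest weights, and a counital unitary $\F'$ with $\Delta_q=\F'\Delta(\cdot)\F'^{-1}$
and $\R=\F'_{21}q^\Omega\F'^{-1}$, which satisfies the equation of
Prop.~\ref{pr:assoc} (\cite{KL}, in the form of \cite[Theorem~1.1]{NT1}).
\item[(b)] Every unitary 2-cocycle of $(\U(K_q),\Delta_q)$ has the form
$(u\otimes u)\beta\Delta_q(u)^{-1}$, with $u$ unitary and $\beta$ a circle-valued
2-cocycle on the weight lattice. This is the factorization theorem of
\cite[Sec.~3]{NY}, since $K_q$ is coamenable and its maximal Kac subgroup is $T$
\cite{To}.
\end{itemize}

\begin{Theorem}
\label{th:twist}
For $h>0$ there is a $*$-isomorphism $\U(K_q)\to\U(K)$ which carries $\Delta_q$ to
$\Delta_h$ and $\R$ to $\R_h$.
\end{Theorem}

\begin{proof}
By (a) and Prop.~\ref{pr:assoc}, $\F\F'^{-1}$ is a unitary 2-cocycle. Write it as in
(b). Then $\R_h$ is conjugate to $\beta_{21}\R\beta^{-1}$. Since $\R$ is triangular, the
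eigenvalues of $\R_h$ on $V_\lambda\otimes V_\nu$ are
$q^{(\lambda',\nu')}\beta(\nu',\lambda')/\beta(\lambda',\nu')$, where $\lambda',\nu'$ run
through the weights. Let $\lambda$ and $\nu$ be strictly dominant. Then
$(\lambda',\nu')=(\lambda,\nu)$ only for the pairs $(w\lambda,w\nu)$ with $w$ in the Weyl
group $W$. Hence exactly $|W|$ eigenvalues have modulus $q^{(\lambda,\nu)}$.

On the other hand, the product $v_{w\lambda}\otimes v_{w\nu}$ of classical extremal
vectors is annihilated by every $\Omega^\alpha$. By Eq.~\eqref{eq:F} it is fixed by $\F$
and $\F_{21}$, so it is an eigenvector of $\R_h$ with eigenvalue $q^{(\lambda,\nu)}$.
These vectors account for all $|W|$ eigenvalues, and we conclude that
$\beta(\lambda,\nu)=\beta(\nu,\lambda)$.

The quotient $\beta_{21}/\beta$ is a bicharacter, and strictly dominant weights generate
the lattice. So $\beta$ is symmetric, hence a coboundary, and can be absorbed into $u$.
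The required isomorphism is conjugation by $u$.
\end{proof}

\section{Star Products of Smooth Functions}
\label{sec:star}

\subsection{The Compact Group}

Let $\mu:C^\infty(K^2)\to C^\infty(K)$ be restriction to the diagonal. The product dual
to $\Delta_h$ is
\begin{equation}
\label{eq:star}
 f\star_hg=\mu_h(f\otimes g):=\mu\bigl(\F^{-1}\tr(f\otimes g)\tl\F\bigr).
\end{equation}
By construction it is covariant. For $f,g\in\Ocal(K)$ and $a\in\U(K)$,
\begin{equation}
\label{eq:cov}
 (f\star_hg)\tl a=\mu_h\bigl((f\otimes g)\tl\Delta_h(a)\bigr),
\end{equation}
and similarly for the left action.

\begin{Theorem}
\label{th:star}
Eq.~\eqref{eq:star} defines a continuous bilinear map
$C^\infty(K)\times C^\infty(K)\to C^\infty(\mathbb R\times K)$. For each $h$ the product
is associative with unit $1$, and the undeformed coproduct is a homomorphism. For
$h>0$ the subalgebra $\Ocal(K)$ is the Hopf algebra $\Ocal(K_q)$. The Taylor series of
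$\star_h$ at $h=0$ is a bidifferential star product for the standard Poisson--Lie
structure.
\end{Theorem}

\begin{proof}
Continuity and the form of the Taylor coefficients follow from
Prop.~\ref{pr:smooth}. The algebraic statements hold on $\Ocal(K)$ by
Prop.~\ref{pr:assoc} and Theorem~\ref{th:twist}, and the identities extend by density.
By Eq.~\eqref{eq:first}, $\frac ih(f\star_hg-g\star_hf)$ tends to
\[
 \{f,g\}(k)=\langle f\otimes g,[r,k\otimes k]\rangle,\qquad
 r=i\pi\sum_{\alpha>0}(\Omega^\alpha-\Omega^{-\alpha})\in\Lambda^2\mathfrak k .\qedhere
\]
\end{proof}

\subsection{Real Structures and Norms}

As in the formal case \cite{Bl1}, the involution involves a group-like element
$\sigma$. Here $\sigma$ is the positive square root of the Woronowicz character. It
grows exponentially in $\lambda$, so it does not act on smooth functions. The remedy is
to move half of it into the embedding in the $C^*$-algebra $C(K_q)$. We use the
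automorphism $\iota_h(f)=\sigma^{-1/2}\tr f\tl\sigma^{1/2}$ of $(\Ocal(K),\star_h)$. The
general facts on compact quantum groups needed below can be found in \cite{NT3}.

\begin{Proposition}
\label{pr:strict}
For $h\ge0$ the map $\iota_h$ extends to an isomorphism of $(C^\infty(K),\star_h)$ onto a
dense $*$-subalgebra of $C(K_q)$. For smooth $f,g$ the norm $\|f\|_h:=\|\iota_hf\|$ is
continuous in $h$, and
\[
 \bigl\|\tfrac ih(f\star_hg-g\star_hf)-\{f,g\}\bigr\|_h=O(h).
\]
Thus we obtain a strict deformation quantization \cite{Ri1} of all of $C^\infty(K)$.
\end{Proposition}

\begin{proof}
The coalgebra and the involution of $\U(K)$ are undeformed, so the unitary matrix
representations of $K$ and $K_q$ have the same coefficients. Let $(u_{ij})$ be an
irreducible one in which $\sigma$ is diagonal. Then
$\bar u_{ij}=(\sigma_i/\sigma_j)u_{ij}^*$ is the dual unitary representation, in which
$\sigma$ has the eigenvalues $\sigma_i^{-1}$. Hence
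\[
 \iota_h(u_{ij})^*=\iota_h(\bar u_{ij}),\qquad
 \|\iota_h(u_{ij})\|^2=\|u_{ij}\|\,\|\bar u_{ij}\|\le1 .
\]
By the first relation the involution pulled back by $\iota_h$ preserves all Sobolev
norms. By the second, $\|f\|_h$ is bounded by a Sobolev norm independent of $h$. So
$\iota_h$ extends, with $*$-closed range. The extension is injective because the
Peter--Weyl projections are continuous on $C(K_q)$. The commutator estimate now follows
from Theorem~\ref{th:star}.

It remains to prove continuity of the norm, and by the uniform bound it suffices to
do so on $\Ocal(K)$. The matrix $u^*$ is the unique solution $v$ of the finite linear
system $u\star_hv=1$, so it is continuous in $h$. Hence so are the involution, the
antipode, and $\sigma$. The Haar state is the classical integral, and it is faithful.
Thus $\|a\|=\sup_n\bigl(\int(a^*\star_ha)^{\star n}\bigr)^{1/2n}$ is lower semicontinuous.
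If $h_n\to h$, then $\limsup_n\|\cdot\|_{h_n}$ is a $C^*$-seminorm for the structure at
$h$. By coamenability it is dominated by $\|\cdot\|_h$.
\end{proof}

\subsection{Quantum Spaces}

Since $\F$ commutes with $\Delta(T)$, the space $C^\infty(K/T)$ is a covariant subalgebra
for $\star_h$. Next we consider the two spaces of \cite{Bl1} which have compact symmetry.
Let $K=SU(2)$, and view $\mathbb R^4$ as the set of real multiples of matrices in $K$.
Define
\begin{align*}
 (f\star_hg)(x)&=\bigl\langle f(k_1x)\,g(k_2x),\ \F\bigr\rangle
 &&\text{on }\mathbb C^2,\\
 (f\star_hg)(x)&=\bigl\langle f(k_1xl_1)\,g(k_2xl_2),\ \F\otimes\F^{-1}\bigr\rangle
 &&\text{on }\mathbb R^4,
\end{align*}
where $\F$ is paired with $(k_1,k_2)$ and $\F^{-1}$ with $(l_1,l_2)$.

\begin{Proposition}
\label{pr:flat}
These are covariant associative products on the entire functions on $\mathbb C^2$ and on
$C^\infty(\mathbb R^4)$. They are smooth in $h$ and have bidifferential Taylor
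coefficients. For $h>0$ the polynomials form the quantum plane and quantum Euclidean
4-space.
\end{Proposition}

\begin{proof}
The analytic statements follow from Prop.~\ref{pr:smooth}, and covariance holds as in
Eq.~\eqref{eq:cov}. On each sphere $|x|=\mathrm{const}$ the second product is
Eq.~\eqref{eq:star}, so it is associative. The polynomials are spanned by the products of
$|x|^{2j+2n}$ with matrix coefficients of spin $j$. They form the subalgebra of
$\mathbb C[|x|]\otimes\Ocal(SU_q(2))$ generated by the $|x|u_{ij}$ of spin $\frac12$. This is
the algebra of quantum $2\times2$ matrices, with quantum determinant $|x|^2$.

For the first product let $v\in\mathbb C^2$ be a highest weight vector. The map sending
$f$ to $k\mapsto f(kv)$ is injective on entire functions. It is a homomorphism into
$(C^\infty(K),\star_h)$, because $\F$ fixes products of highest weight vectors. Since $\F$
is invertible, the polynomials are generated in degree one. By covariance the spin-$0$
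part of the product of two generators vanishes, which is the relation of the quantum
plane. The dimensions in each degree show that there are no further relations.
\end{proof}

Now let $K$ be arbitrary and let $L$ be the fixed group of an involution $\theta$. A formal
covariant product on $K/L$ was found by Donin and Shnider \cite{DS}. For an exact one we use
the cyclotomic associator of Enriquez \cite{En}, in the unitary form of
\cite[Sec.~3]{DNTY}. Let $\Omega^L$ and $C^L$ be the Casimir tensor and the Casimir element
of $L$, and put $\Omega^\theta=(\theta\otimes\id)\Omega$. Then $\Psi_{0,1,2}$ is the transport
from $0$ to $1$, regularized like $\Phi$, of
\[
 \partial_w\psi=ih\Bigl(\frac{2\Omega^L_{01}+C^L_1}{w}+\frac{\Omega_{12}}{w-1}
 +\frac{\Omega^\theta_{12}}{w+1}\Bigr)\psi ,
\]
where factor $0$ carries a representation of $L$. It is $L$-invariant and satisfies
\begin{equation}
\label{eq:pentagon}
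 \Phi_{1,2,3}\,\Psi_{0,12,3}\,\Psi_{0,1,2}=\Psi_{0,1,23}\,\Psi_{01,2,3}.
\end{equation}
Let $B\in\U(K^2)$ be its value when factor $0$ is trivial.

\begin{Proposition}
\label{pr:sym}
The formula $f\star_hg=\mu(B\tr(f\otimes g)\tl\F)$ defines a covariant associative product
on $C^\infty(K/L)$. It is smooth in $h$, and its Taylor series is a bidifferential star
product.
\end{Proposition}

\begin{proof}
Split the transport at $w=\frac12$ and substitute $w=\frac12e^{-s}$ and $1-w=\frac12e^{-s}$ in
the two halves. After removing the singular terms as in Eq.~\eqref{eq:M0},
Lemma~\ref{le:smooth} shows that $B$ is smooth. Eq.~\eqref{eq:duhamel} shows that
$B=1+O(h)$ has Taylor coefficients in $U(\g)^{\otimes2}$. The product is right
$L$-invariant because $B$ commutes with $\Delta(L)$, and it satisfies Eq.~\eqref{eq:cov}.

The two triple products at $k$ are pairings with
\[
 \F_{12}\F_{12,3}\,k^{\otimes3}B_{12,3}B_{12}\qquad\text{and}\qquad
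 \F_{23}\F_{1,23}\,k^{\otimes3}B_{1,23}B_{23}.
\]
On products of $L$-fixed vectors, Eq.~\eqref{eq:pentagon} reads
$\Phi B_{12,3}B_{12}=B_{1,23}B_{23}$. So the triple products agree by Prop.~\ref{pr:assoc}.
\end{proof}

\section{The Star Product as a Fourier Integral Operator}
\label{sec:fio}

The Taylor series describes $f\star_hg$ for fixed $f$ and $g$. We now let $0<h\le1$ and
allow the functions to oscillate with frequencies of order $1/h$. On this scale the
product is no longer close to the commutative one.

\subsection{Symbols and Fourier Elements}

Let $H$ be $K$ or $K^2$. A covector $p\in T_k^*H$ determines
$\xi,\eta\in i\operatorname{Lie}H$ by $(x,\xi)=p(ix\cdot k)$ and $(x,\eta)=p(k\cdot ix)$. Thus
\[
 T^*H=\{(\xi,k,\eta):\ \xi=\Ad_k\eta\}.
\]
The operators $f\mapsto hx\tr f$ and $f\mapsto f\tl hx$ have the semiclassical principal
symbols $(x,\eta)$ and $(x,\xi)$. A \emph{cutoff} is a central element
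$\chi_h=\chi(h^2C)$, where $C\ge0$ is the Casimir of $H$ and $\chi\in C_c^\infty(\mathbb R)$ is
real. It acts as a pseudodifferential operator with principal symbol $\chi(|\eta|^2)$. For
the semiclassical calculus we refer to \cite{Zw,GS}, and we fix a quantization map
$\mathrm{Op}_h$.

A family of operators $P_h$ is a \emph{Fourier integral operator} with canonical relation
$\Lambda$ if, for every cutoff, the kernel of $P_h\chi_h$ is a finite sum of integrals
\begin{equation}
\label{eq:osc}
 h^{-\nu}\int e^{i\varphi(x,y,\vartheta)/h}\,a(x,y,\vartheta;h)\,d\vartheta,\qquad
 a\sim\sum_{j\ge0}h^ja_j,
\end{equation}
up to $O(h^\infty)$ in $C^\infty$. Here $a$ has compact support, and $\varphi$ is a real
nondegenerate phase function which parametrizes a part of $\Lambda$.

\begin{Definition}
A unitary family $a_h\in\U(H)$ is a Fourier element if $f\mapsto a_h\tr f$ is a Fourier
integral operator whose canonical relation is the graph of a symplectomorphism
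\begin{equation}
\label{eq:kappa}
 (\xi,k,\eta)\longmapsto\bigl(\xi,\ k\,z(\eta)^{-1},\ \Ad_{z(\eta)}\eta\bigr),
\end{equation}
with $z$ smooth and $H$-valued.
\end{Definition}

Fourier elements form a group, and by unitarity their principal symbols vanish nowhere.

\begin{Definition}
Let $V$ be a finite dimensional Hilbert space. A family
$a_h(s)\in\operatorname{End}V\otimes\U(H)$, continuous in $s\ge0$, is moderate if for every
cutoff and every $N$
\[
 \Bigl\|a_h(s)\chi_h\tr\,\cdot\,-\sum_{j<N}h^j\mathrm{Op}_h(a_j(s))\Bigr\|_{L^2\to L^2}
 \le h^Np_N(s)
\]
with a polynomial $p_N$. The $a_j(s)$ are required to be smooth functions supported in
$\operatorname{supp}\chi(|\eta|^2)$, continuous in $s$, with every $C^k$ norm polynomially
bounded in $s$. A moderate family which does not depend on $s$ is called a symbol.
\end{Definition}

The leading coefficient $a_0$ is $\chi(|\eta|^2)$ times a function independent of $\chi$, the
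principal symbol. By left invariance it depends only on $s$ and $\eta$.

\begin{Lemma}
\label{le:symbols}
\begin{itemize}
\item[\textup{(i)}] Moderate families form a $*$-algebra which contains $hx$ for all
$x\in\operatorname{Lie}H$. The principal symbol is multiplicative.
\item[\textup{(ii)}] If $a$ is a self-adjoint symbol, then $e^{isa}$ is moderate and $e^a$ is a
symbol.
\item[\textup{(iii)}] If $M$ is moderate and self-adjoint, then $Z[M]$ is a symbol.
\item[\textup{(iv)}] If $V=\mathbb C$ and $hM$ is moderate and self-adjoint, then $Z[M]$ is a
Fourier element.
\end{itemize}
In \textup{(ii)} and \textup{(iii)} the principal symbol is obtained by applying the same
operation to the principal symbol of $a$ or $M$.
\end{Lemma}

The proof is deferred to the appendix. The right action is reduced to the left one by the
antiunitary map $(If)(k)=\overline{f(k^{-1})}$. It satisfies $f\tl a=I(a^*\tr If)$ and acts on
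$T^*H$ by $(\xi,k,\eta)\mapsto(\eta,k^{-1},\xi)$. So a symbol acting from the right has the
same principal symbol, evaluated at $\xi$.

\subsection{The Twist}

\begin{Theorem}
\label{th:fio}
The twist $\F_h$ is a Fourier element of $\U(K^2)$.
\end{Theorem}

\begin{proof}
We use Eq.~\eqref{eq:factor}. The factors $e^{-im_1}=Z[-m_1]$ and $e^{ihY}=Z[hY]$ are Fourier
elements by Lemma~\ref{le:symbols}. It remains to show that $hM^0$ and $hM^\infty$ are
moderate. The general Egorov theorem gives bounds exponential in $s$, which is not enough.
Instead we solve the long-time Heisenberg equations exactly.

Let $x_a$ be an orthonormal basis of $\p$, with $[x_a,x_b]=i\sum_cf_{abc}x_c$. The $f_{abc}$ are
real and totally antisymmetric. Put $X_a=x_a\otimes1$. Writing $1\otimes x_b=\Delta(x_b)-X_b$,
we find
\[
 [h\Omega,X_a]=\sum_cX_cJ_{ca},\qquad
 J_{ca}=ih\sum_bf_{bac}\,\Delta(x_b)-h\kappa\,\delta_{ca},
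\]
where the real constant $\kappa$ is defined by $i\sum_{b,c}f_{bac}x_cx_b=\kappa x_a$. The matrix
$J$ is a self-adjoint symbol, and its entries commute with $\Omega$. Therefore
\[
 e^{ish\Omega}\,hX_a\,e^{-ish\Omega}=\sum_chX_c\,(e^{isJ})_{ca}.
\]
By Lemma~\ref{le:symbols}~(i) and (ii), $hM^0$ is moderate.

Next, conjugation by $D=D(e^s)$ fixes $\mathfrak a\otimes1$ and $1\otimes\mathfrak a$, while
\begin{align*}
 D^{-1}(e_\alpha\otimes1)D&=e^{-ie^s\alpha(m)}\,e_\alpha\otimes e^{-ish\alpha},\\
 D^{-1}(1\otimes e_\alpha)D&=e^{-ish\alpha}\otimes e_\alpha .
\end{align*}
So it turns polynomials in $h$, $hx\otimes1$, and $1\otimes hx$ into moderate families. The
commutator in Eq.~\eqref{eq:E} has filtration degree $3$. Hence
\[
 \tilde Y=h^2D^{-1}YD,\qquad \tilde P_v=ih^3D^{-1}[Y,\Omega^0+v\Omega']D
\]
are moderate, and
\[
 hM^\infty=-\tilde Y+\int_0^1e^{ive^{-s}\tilde Y/h}\,\tilde P_v\,e^{-ive^{-s}\tilde Y/h}\,dv .
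\]
After a cutoff, the Hamiltonians $ve^{-s}\tilde Y(s)$ have coefficients and remainders which
are bounded uniformly in $v$ and $s$. We apply Egorov's theorem for time $1$
\cite[Ch.~11 and 15]{Zw}. Its coefficients and remainders are linear in $\tilde P_v$, with
constants depending on finitely many seminorms of the Hamiltonian. So the integrand is
moderate uniformly in $v$, and $hM^\infty$ is moderate.
\end{proof}

We also need the twist with one representation held fixed. Let $(V,\rho)$ be a faithful
finite dimensional unitary representation of $K$, extended holomorphically to $G$.

\begin{Proposition}
\label{pr:oneleg}
The elements $(\rho\otimes\id)(\F)$ and $(\rho\otimes\id)(\F_{21})$ are symbols. Their
principal symbols are $\rho(c_+(\eta))$ and $\rho(c_-(\eta))$, with smooth maps
$c_\pm:\p\to K$. The element $(\rho\otimes\id)(\R_h^{-1})$ is a symbol with principal symbol
$\rho(b(\eta))$, where
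\begin{equation}
\label{eq:b}
 b(\eta):=c_+(\eta)\,e^{\pi\eta}\,c_-(\eta)^{-1}
 =1+\pi\Bigl(\eta^0+2\sum_{\alpha>0}\eta^\alpha\Bigr)+O(|\eta|^2).
\end{equation}
\end{Proposition}

\begin{proof}
After applying $\rho\otimes\id$, the elements $m_1$, $h\Omega$, $h\Omega^0$, and $hY$ are
self-adjoint symbols. Their principal symbols are the images under $\rho$ of $m$, $\eta$,
$\eta^0$, and $-i\sum_\alpha\eta^\alpha/\alpha(m)$. Now $M^0$ and $M^\infty$ themselves are
moderate, so Eq.~\eqref{eq:factor} and Lemma~\ref{le:symbols} show that
$(\rho\otimes\id)(\F)$ is a symbol. Its principal symbol is the limit \eqref{eq:F} for the
equation $\partial_t\psi=i(m+\eta/t)\psi$, which lies in $K$. For $\F_{21}$ we replace $m$ by
$-m$.

The statement on $\R_h^{-1}=\F e^{\pi h\Omega}\F_{21}^{-1}$ follows from
Lemma~\ref{le:symbols}~(ii). The computation of Eq.~\eqref{eq:first} applies to $c_\pm$, with
$\eta^\alpha$ in place of $h\Omega^\alpha$, and gives the expansion in Eq.~\eqref{eq:b}.
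\end{proof}

\subsection{The Symplectic Double Groupoid}

We recall the construction of Lu and Weinstein \cite{LW}. Every $g\in G$ has two Iwasawa
decompositions
\[
 g=\mathsf l(g)\,\src(g)=\tgt(g)\,\mathsf r(g),\qquad
 \src(g),\tgt(g)\in K,\quad \mathsf l(g),\mathsf r(g)\in AN .
\]
They make $G$ a groupoid over $K$ and a groupoid over $AN$, with the products
\begin{align}
\label{eq:lw1}
 g_1\bullet g_2&=g_1\,\src(g_1)^{-1}g_2 &&\text{if }\src(g_1)=\tgt(g_2),\\
\label{eq:lw2}
 g_1\circ g_2&=g_1\,\mathsf r(g_1)^{-1}g_2 &&\text{if }\mathsf r(g_1)=\mathsf l(g_2).
\end{align}
There is a symplectic form $\omega_G$ for which the graphs of both products are Lagrangian.
Along $K$ it pairs the right translates of $\an$ and $\mathfrak k$ by a constant multiple of
$\operatorname{Im}(\cdot,\cdot)$. We take this constant to be $\pm1/\pi$, with the sign fixed
by the convention for the canonical form of $T^*K$. The first groupoid is the symplectic
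groupoid of the Poisson manifold $K$.

The coproduct of $C^\infty(K)$ is pullback by the group law. Its canonical relation is
therefore the transposed graph of the product
\begin{equation}
\label{eq:cotangent}
 (\xi,k,\eta)\circ(\eta,k',\zeta)=(\xi,kk',\zeta)
\end{equation}
on $T^*K$. To compare the two sides we define
\begin{equation}
\label{eq:Theta}
 \Theta:T^*K\to G,\qquad \Theta(\xi,k,\eta)=c_+(\xi)\,e^{\pi\xi}\,k\,c_-(\eta)^{-1}.
\end{equation}
Up to normalization $b$ is Boalch's Stokes map \cite{Bo1}, and classical monodromy maps of the
type of $\Theta$ appear in \cite{Bo2,Xu1}. We will not use those results. The properties of $b$
and $\Theta$ will follow from the exact identities of the quantum group.

\begin{Theorem}
\label{th:main}
The product $\mu_h$ of $K_q$ is a Fourier integral operator with nowhere vanishing principal
symbol. The map $\Theta$ is a symplectomorphism from $T^*K$ onto $(G,\omega_G)$. It carries the
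canonical relation of $\mu_h$ onto the graph of the product \eqref{eq:lw1}. It carries the
product \eqref{eq:cotangent}, which belongs to the coproduct of $K_q$, to the product
\eqref{eq:lw2}.
\end{Theorem}

\begin{proof}
\emph{Step 1: the canonical relation.} Let $z=(z_1,z_2):\p\times\p\to K^2$ belong to the Fourier
element $\F^{-1}$ as in Eq.~\eqref{eq:kappa}. Conjugating by $I$, we see that
$f\mapsto\F^{-1}\tr f\tl\F$ is a unitary Fourier integral operator on $K^2$ for the map
\[
 (\xi,k,\eta)\longmapsto
 \bigl(\Ad_{z(\xi)}\xi,\ z(\xi)\,k\,z(\eta)^{-1},\ \Ad_{z(\eta)}\eta\bigr).
\]
The restriction $\mu$ is a Fourier integral operator with nowhere vanishing symbol. Its
relation adds covectors over the same point. Composition with the graph of a symplectomorphism
is transversal, so $\mu_h$ is a Fourier integral operator with nowhere vanishing symbol. Its
relation $\Lambda$ is a closed Lagrangian submanifold of dimension $3\dim K$. It relates
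$(\xi_j,k_j,\eta_j)$, $j=1,2$, to $(\xi,k,\eta)$ if and only if
\begin{equation}
\label{eq:Lambda}
\begin{aligned}
 k&=z_j(\xi_1,\xi_2)\,k_j\,z_j(\eta_1,\eta_2)^{-1}\qquad(j=1,2),\\
 \xi&=\xi_1*\xi_2:=\Ad_{z_1(\xi_1,\xi_2)}\xi_1+\Ad_{z_2(\xi_1,\xi_2)}\xi_2 .
\end{aligned}
\end{equation}

\emph{Step 2: equations satisfied on $\Lambda$.} Suppose that $P\mu_h=\mu_hQ$, where $P$ and $Q$
are pseudodifferential after cutoffs. Then the principal symbols of $P$ and $Q$ agree on
$\Lambda$, because that of $\mu_h$ does not vanish. We apply this to covariance and to
associativity.

The entries $L_{ij}$ of $(\rho\otimes\id)(\R_h^{-1})$ satisfy
$\Delta_h(L_{ij})=\sum_kL_{ik}\otimes L_{kj}$, by Theorem~\ref{th:twist} and quasitriangularity.
Eq.~\eqref{eq:cov} and Prop.~\ref{pr:oneleg} yield
\begin{equation}
\label{eq:hom}
 b(\xi_1*\xi_2)=b(\xi_1)\,b(\xi_2).
\end{equation}
This holds for all $\xi_1,\xi_2\in\p$, since we may take $k_1=k_2=1$ in Eq.~\eqref{eq:Lambda}.

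Let $u_{ij}$ be the matrix coefficients of $\rho$, and write $F=(\rho\otimes\id)(\F)$. Then
\[
 u_{ij}\star_hf=\sum_{k,l}u_{kl}\cdot\bigl((F^{-1})_{lj}\tr f\tl F_{ik}\bigr),
\]
and $f\star_hu_{ij}$ is given by the same formula with $\F_{21}$. So left and right multiplication
by $u_{ij}$ are pseudodifferential, with principal symbols $u_{ij}\circ t$ and $u_{ij}\circ s$,
where
\[
 t=c_+(\xi)\,k\,c_+(\eta)^{-1},\qquad s=c_-(\xi)\,k\,c_-(\eta)^{-1}.
\]
Associativity of the products $u_{ij}\star f\star g$, $f\star u_{ij}\star g$, and
$f\star g\star u_{ij}$ now gives
\begin{equation}
\label{eq:st}
 t=t_1,\qquad s_1=t_2,\qquad s=s_2\qquad\text{on }\Lambda .
\end{equation}
Moreover, $e^{\pi\xi}k=ke^{\pi\eta}$ implies
\begin{equation}
\label{eq:two}
 \Theta=b(\xi)\,s=t\,b(\eta).
\end{equation}

\emph{Step 3: $b$ is a diffeomorphism onto $AN$.} The map $\eta\mapsto\Ad_{z(\eta)}\eta$ of
$\p\times\p$ is onto, because the map \eqref{eq:kappa} is. It preserves the length of each
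component. So every $\xi\in\p$ has the form $\xi_1*0$, and then $b(\xi)=b(\xi_1)$.

By Eq.~\eqref{eq:b}, $db_0$ is a real linear isomorphism $\p\to\an$. Differentiating
Eq.~\eqref{eq:hom} at $\xi_2=0$ shows that the image of $db_\xi$ contains the left translate
$b(\xi)(\an)$. By dimension the two spaces are equal. As $b(0)=1$, it follows that $b$ takes
values in $AN$ and is a local diffeomorphism. It is proper because $b(\xi)\in Ke^{\pi\xi}K$.
Hence it is a covering of the simply connected group $AN$, that is, a diffeomorphism.

\emph{Step 4: the two products.} By Step 3, Eq.~\eqref{eq:two} displays the Iwasawa
decompositions of $\Theta$. In particular $s=\src\circ\Theta$ and $t=\tgt\circ\Theta$. From
$g=\Theta(\xi,k,\eta)$ we recover $\xi$ and $\eta$ smoothly through $b(\xi)=\mathsf l(g)$ and
$b(\eta)=\mathsf r(g)$. Then we recover $k=c_-(\xi)^{-1}\src(g)c_-(\eta)$. So $\Theta$ is an
injective immersion between connected manifolds of equal dimension. It is proper because
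$\Theta\in Ke^{\pi\xi}K$, hence a diffeomorphism.

Let $g_1,g_2,g$ be the images under $\Theta$ of the three components of a point of $\Lambda$. By
Eqs.~\eqref{eq:hom} and \eqref{eq:st}, the pair $g_1,g_2$ is composable and
\[
 g=b(\xi_1)\,b(\xi_2)\,s_2=g_1\bullet g_2 .
\]
The graph of $\bullet$ is diffeomorphic to $AN\times AN\times K$. It is connected and contains the
image of $\Lambda$ as a closed submanifold of full dimension. Hence the two are equal.

The function $s$ is multiplicative for the product \eqref{eq:cotangent}. By Eq.~\eqref{eq:two},
$\Theta$ therefore maps this product to $b(\xi)s_1s_2=g_1b(\eta)^{-1}g_2=g_1\circ g_2$.

\emph{Step 5: the symplectic form.} Since $\Lambda$ is Lagrangian, $\Theta$ transports the
canonical form to a symplectic form which is multiplicative for $\bullet$. On a groupoid with
connected source fibers, a closed multiplicative 2-form is determined by the pairing it induces
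between $\ker d\src$ and the tangent bundle of the units \cite[Sec.~3]{BCWZ}.

Here the units are the zero section, on which $\Theta(0,k,0)=k$. The canonical form pairs a
vector $v\in\ker ds$ with $ix\cdot k$ to $\pm(d\xi(v),x)$. By Eq.~\eqref{eq:two}, $d\Theta(v)$ is
the right translate of $y=db_0(d\xi(v))$. By Eq.~\eqref{eq:b},
$\operatorname{Im}(y,ix)=\pi(d\xi(v),x)$. So the pairing is that of $\omega_G$.
\end{proof}

\section{Conclusion}

The Hopf algebra $\Ocal(K_q)$, the formal twist star product, and the symplectic double groupoid
all come from the single family of products \eqref{eq:star} on $C^\infty(K)$. The first is its
restriction to matrix coefficients, the second is its Taylor series (Theorem~\ref{th:star}), and
the third describes it at frequencies of order $1/h$ (Theorem~\ref{th:main}). In particular, when
two wave packets are multiplied, their momenta combine by the group law of $AN$, as stated in
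Eq.~\eqref{eq:hom}. Their product is $O(h^\infty)$ unless the corresponding points of $G$ are
composable. We have not claimed that the formal series converges. It is an asymptotic expansion
in the $C^\infty$ topology.

All our estimates rest on unitarity. This excludes the third example of \cite{Bl1}, quantum
Minkowski space. Its twist contains a factor $\R^{-1}$, whose norm on the product of two spin-$j$
representations is at least $q^{-2j^2}$. That twist is therefore not a distribution on the compact
form, and an exact product of smooth functions on Minkowski space would require another argument.

\appendix
\section{Appendix}

\textit{Proof of Lemma~\ref{le:symbols}.} Fix a cutoff $\chi$ and a second cutoff $\tilde\chi$
which equals $1$ near $\operatorname{supp}\chi$. Cutoffs are central. We may therefore multiply
any generator by $\tilde\chi_h$ without affecting its self-adjointness or the action of its
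propagator on the range of $\chi_h$.

(i) We have $aa'\chi_h=(a\tilde\chi_h)(a'\chi_h)$. In the formulas for products and adjoints of
pseudodifferential operators, each coefficient is a differential expression, and each remainder
is bounded by finitely many $C^k$ norms. Polynomial bounds are thus preserved.

(ii), (iii) Let $Q(s)$ be $a\tilde\chi_h$ in case (ii) and $e^{-s}M(s)\tilde\chi_h$ in case (iii),
with coefficients $q_j(s)$. Let $Z$ solve $\partial_sZ=iQZ$ with $Z(0)=\chi_h$. Inserting
$Z\sim\sum_jh^j\mathrm{Op}_h(z_j)$ gives
\[
 \partial_sz_j=iq_0z_j+r_j ,
\]
where $r_j$ is a finite sum of bidifferential expressions in the $q_l$ and the $z_n$ with $n<j$.
A derivative of $z_j$ satisfies an equation of the same form, whose inhomogeneous term also
involves lower derivatives of $z_j$. Since $q_0$ is Hermitian,
$|z_j(s)|\le|z_j(0)|+\int_0^s|r_j|$, and likewise for the derivatives. By induction all $C^k$
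norms grow at most polynomially. In case (iii) every $q_l$ carries a factor $e^{-s}$, so the
$z_j(s)$ converge in $C^\infty$.

The sum over $j<N$ solves the equation up to an error of norm $h^Np(s)$ in case (ii) and
$h^Ne^{-s}p(s)$ in case (iii), with a polynomial $p$. Since the exact propagator is unitary, this
sum differs from $Z$ by at most $O(h^N)$ plus the integral of the error. This proves the claims
for $e^{isa}$ and $Z[M]$. For $e^a$ we solve $\partial_sZ=a\tilde\chi_hZ$ on $[0,1]$ in the same
way, with Gronwall's inequality in place of unitarity.

(iv) In the variable $\tau=1-e^{-s/2}$, Eq.~\eqref{eq:Z} becomes
\[
 \frac hi\,\partial_\tau Z=P(\tau)Z,\qquad P(\tau)=2e^{-s/2}\,hM(s)\,\tilde\chi_h .
\]
Since $hM$ is moderate, the coefficients $p_j(\tau)$ of $P$ extend by $p_j(1)=0$ to continuous maps
$[0,1]\to C_c^\infty(T^*H)$, and the remainders are uniform in $\tau$. Thus $Z[M]$ is a propagator
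over a compact time interval.

On a short subinterval, and after a microlocal partition of unity, the WKB construction
\cite[Sec.~10.2]{Zw} gives a parametrix of the form \eqref{eq:osc}. Its phase solves the
Hamilton--Jacobi equation of $p_0$, and its amplitudes solve transport equations. These equations
are solved by integrating along the flow, so the $p_j$ are never differentiated in $\tau$ and their
continuity suffices. By unitarity and Duhamel's formula, the parametrix differs from the propagator
by $O(h^\infty)$ in operator norm. Cutoffs on both sides turn this into an estimate of the kernel
in $C^\infty$. Composing finitely many such operators shows that $Z[M]$ is a Fourier integral
operator for the time-one map of the flow.

Finally, $p_0$ depends only on $\tau$ and $\eta$. Its flow therefore commutes with left translations
and preserves $\xi$, so it has the form \eqref{eq:kappa}. It also preserves $|\eta|=|\xi|$. Hence
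the maps obtained for different cutoffs fit together to a symplectomorphism of $T^*H$. \qed

\end{document}
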